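\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\lambda}
\newcommand{\pd}{\partial}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title{Sharp decay and scattering for large solutions\\ of the two-dimensional Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
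We determine the large time behavior of localized solutions of the two-dimensional Toda lattice, with no restriction on their size. Every finite energy solution with integrable data tends to zero uniformly and scatters in the energy norm, to the same linear wave in both time directions. For smoother data with one moment we obtain the optimal decay rate $|t|^{-1/2}$. The proof combines the $\bar\partial$ method with a complex frequency variable in which the phase is harmonic, a device used by Kazeykina and Mu\~noz for the Novikov--Veselov equation.
\end{abstract}

\section{Introduction. Main results}

This paper concerns the Cauchy problem for the two-dimensional Toda lattice
\begin{equation}\label{toda}
\pd_t^2q_n-\pd_x^2q_n=e^{r_n}-e^{r_{n+1}},\qquad r_n:=q_{n-1}-q_n,\qquad (q,\pd_tq)|_{t=0}=(q^0,p^0).
\end{equation}
The unknown $q(t)$ is a real function of $y=(n,x)\in\Gamma:=\Z\times\R$. An integral with no indicated measure means $\sum_n\int dx$. With the shift $(Tq)_n=q_{n+1}$, the linearized equation and its dispersion relation are
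\begin{equation}\label{lin}
\pd_t^2u-\pd_x^2u=(T-2+T^{-1})u,\qquad \Omega(\theta,\xi)=\big(\xi^2+4\sin^2(\theta/2)\big)^{1/2}.
\end{equation}

Equation \eqref{toda} is one of the basic integrable systems in $2+1$ dimensions \cite{Mik}. Its $x$-independent solutions solve the classical Toda lattice, and the KP-II equation is one of its continuum limits. Put
\begin{gather*}
b:=-(\pd_t+\pd_x)q,\qquad v:=e^r-1,\qquad V:=b+vT^{-1},\qquad V':=b-vT^{-1},\\
L_0:=2\pd_x-T-T^{-1},\qquad M_0:=2\pd_t-T+T^{-1}.
\end{gather*}
Solutions of \eqref{toda} satisfy the Lax identity
\begin{equation}\label{lax}
[L_0-V,\,M_0-V']=0 .
\end{equation}
The conserved energies of \eqref{toda} and \eqref{lin} are
\[
H[q]=\int \frac{q_t^2+q_x^2}2+e^r-1-r,\qquad H_0[u]=\frac12\int u_t^2+u_x^2+(Tu-u)^2 .
\]
We use the real spaces
\[
Y:=\{(q,p):\ q,\ q_x,\ p\in L^1(\Gamma)\},\qquad X:=\{(q,p)\in Y:\ q_x,\ p\in L^2(\Gamma)\}.
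\]
The problem is globally well-posed in $X$. This elementary fact and \eqref{lax} are checked in Appendix \ref{A}.

\medskip

The question we address is whether every localized solution disperses. For the classical lattice the answer is no, since solitons emerge; see \cite{KT}. For \eqref{toda} the question is delicate even for small data. The nonlinearity is quadratic, and linear waves decay only like $|t|^{-1/2}$. The long wave limit of \eqref{toda} is a quasilinear wave equation without null condition, and for equations of this type generic small solutions blow up \cite{Al}.

An inverse scattering formalism for \eqref{toda} was developed by Lipovskii and Shirokov \cite{LS} and by Villarroel and Ablowitz \cite{VA}. Dispersive shocks are studied in \cite{KR,CBCK}, and Mizumachi \cite{Miz} proved the linear stability of line solitons. We know of no rigorous description of the large time behavior of localized solutions, even small ones.

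More is known for KP-II. Small solutions scatter \cite{HHK}, and their asymptotics are studied in \cite{Kis,Wu}. Grinevich \cite{Gr} showed, by counting nodal domains, that the direct transform is nonsingular for large real exponentially decaying potentials. Recently Chen \cite{Chen} proved scattering for large localized KP-II data by inverse scattering. This is the closest result to ours. We have not compared the two proofs in detail, and we claim no priority for steps they may share.

\begin{thm}\label{T1}
Let $(q^0,p^0)\in X$. Then $\|q(t)\|_{L^\infty}\to0$ as $|t|\to\infty$, and there is a solution $u$ of \eqref{lin} with $H_0[u]=H[q]$ such that
\[
H_0[q-u](t)\longrightarrow0\qquad\text{both as }t\to+\infty\text{ and as }t\to-\infty .
\]
Different data give different linear waves $u$.
\end{thm}

\begin{thm}\label{T2}
Assume that $(1+|y|)\pd_x^jq^0\in L^1$ for $0\le j\le3$ and $(1+|y|)\pd_x^jp^0\in L^1$ for $0\le j\le2$. Then
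\[
\|q(t)\|_{L^\infty}\le C(1+|t|)^{-1/2}.
\]
If, in addition, the data have compact support and $\sum_nq^0_n$, $\sum_np^0_n$ are not both identically zero, then $\|q(t)\|_{L^\infty}\ge c|t|^{-1/2}$ for large $|t|$, with $c>0$.
\end{thm}

In particular there are no lumps or breathers in $X$, and the scattering operator is the identity. Finite energy data outside $X$ are not treated here.

\medskip

Let us describe the proof. Its starting point comes from Kazeykina and Mu\~noz \cite{KM}, who build on \cite{KN}. They write the frequency as a Joukowski-type function of a complex variable. The Novikov--Veselov phase then splits into a holomorphic and an antiholomorphic part, and its stationary points are the roots of one polynomial. They remove neighborhoods of these roots and apply Stokes' formula to the rest.

The irrational symbol $\Omega$ admits the same treatment, with a quadratic polynomial. We use the resulting integration by parts as an identity, $aE=\pd_{\bar z}U+\vartheta$, in which $aE$ is the oscillatory integrand and $U$, $\vartheta$ are small in $L^1$. The nonlinear problem is a $\bar\partial$ equation in the same variable, so this identity also controls the nonlinear solution.

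To reach large data we show that the logarithm of a Fredholm determinant is superharmonic. This excludes singularities of the direct transform and expresses the energy through the scattering data. Finally, an expansion of $q-u$ gives weak convergence, and the equality of energies makes it strong.

Several tools are borrowed. The $\bar\partial$ formalism goes back to \cite{ABF}, and $\bar\partial$ equations for determinants appear in \cite{HN}. Conserved determinants are used to control norms in \cite{KVZ}. The similarity principle is Vekua's \cite{Ve}; it was applied to large scattering data in \cite{GN}. Large data asymptotics by the $\bar\partial$ method were obtained for the defocusing Davey--Stewartson II equation in \cite{Pe,NRT}.

\medskip

\noindent{\bf Notation.} $C_0$ is the space of continuous functions on $\Gamma$ that tend to zero at infinity, and $\C^*=\C\setminus\{0\}$. The constants in $\lesssim$ may depend on the data, but never on $t$, $y$ or the spectral parameter.

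\section{Dispersive estimates}

Let $z=s+i\varphi$ range over the cylinder $\cZ=\C/2\pi i\Z$, with measure $d\nu=ds\,d\varphi$, and put $\la=e^z$. Define
\begin{equation}\label{cv}
\theta=2\varphi,\qquad \xi=\im(\la+\la^{-1})=2\sinh s\sin\varphi,\qquad \omega=\im(\la-\la^{-1})=2\cosh s\sin\varphi .
\end{equation}
Each strip $\cZ_\pm=\{0<\pm\varphi<\pi\}$ is mapped diffeomorphically onto $(\T\setminus\{0\})\times\R$ by $\zeta=(\theta,\xi)$. On it,
\begin{equation}\label{jac}
\omega=\pm\Omega(\theta,\xi),\qquad d\theta\,d\xi=2|\omega|\,d\nu .
\end{equation}
In this variable the phase of \eqref{lin} decouples:
\begin{equation}\label{phase}
E:=e^{-i(n\theta+x\xi+t\omega)}=e^{\bar S-S},\qquad S(z):=nz+x\cosh z+t\sinh z .
\end{equation}
With $\rho:=\cosh s$, it follows directly from \eqref{cv} that
\begin{equation}\label{meas}
\int_{-\pi}^{\pi}\frac{d\varphi}{(1+|\omega|)^2}\lesssim\frac1\rho,\qquad \nu\{|\omega|\le\delta\}\lesssim\min\big(\delta,\log(2+\delta)\big).
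\end{equation}

\begin{lem}[Dispersion estimate]\label{disp}
Let $a$ be locally Lipschitz on each of $\cZ_\pm$, with
\begin{equation}\label{symb}
|a|\lesssim(1+|\omega|)^{-2},\qquad |\nabla a|\lesssim\rho\,(1+|\omega|)^{-2}.
\end{equation}
For $|t|\ge1$ and $y\in\Gamma$ there are a compactly supported function $U$ and a finite measure $\vartheta$ on $\cZ$ such that
\[
aE=\pd_{\bar z}U+\vartheta,\qquad \|U\|_{L^1(\nu)}+|\vartheta|(\cZ)\lesssim|t|^{-1/2}.
\]
\end{lem}

The proof is given in Section \ref{S3}. To state the consequences we need the Cauchy operator of the cylinder,
\[
\cC F:=k*F,\qquad k(z):=\frac1{\pi(e^z-1)} .
\]
We have $\pd_{\bar z}k=\delta_0$ and $|k(z)|\lesssim1+|z|^{-1}$, where $|z|$ is the distance to $0$ in $\cZ$. Let $F\in L^1\cap L^\infty(\nu)$. Then
\begin{equation}\label{kb}
\big\||k|*|F|\big\|_\infty\lesssim\|F\|_1+\|F\|_\infty .
\end{equation}
Moreover $\cC F$ tends to $0$ as $s\to+\infty$ and to $-\frac1\pi\int F\,d\nu$ as $s\to-\infty$. In the latter limit $|k|*|F|\to\frac1\pi\|F\|_1$.

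\begin{cor}\label{corM}
Let $a\in L^1\cap L^\infty(\nu)$, $h=\cC(aE)$ and
\[
\mathcal M(t):=\sup_{y\in\Gamma}\Big(\Big|\int aE\,d\nu\Big|+\int|a||h|\,d\nu\Big).
\]
Then $\mathcal M(t)\to0$ as $|t|\to\infty$. If $a$ satisfies the hypotheses of Lemma \ref{disp}, then $\mathcal M(t)\lesssim|t|^{-1/2}$ for $|t|\ge1$.
\end{cor}

\begin{proof}
If $aE=\pd_{\bar z}U+\vartheta$ with $U$ compactly supported, then $\int aE\,d\nu=\vartheta(\cZ)$ and $h=U+k*\vartheta$. By Fubini's theorem, the quantity under the supremum is at most
\[
C(1+\|a\|_1+\|a\|_\infty)\big(\|U\|_1+|\vartheta|(\cZ)\big).
\]
This gives the second claim. For the first, approximate $a$ in $L^1$ by $a_1\in C_c^\infty(\cZ)$, apply Lemma \ref{disp} to $a_1$, and add $(a-a_1)E$ to $\vartheta$.
\end{proof}

\begin{lem}\label{HY}
Let $a\in L^1\cap L^\infty(\nu)$, and let $F$ be a function on $\cZ$ with $|F(z)|\lesssim(1+|z-z_0|^{-1})|a(z)|$. Then
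\[
\Big\|\int FE\,d\nu\Big\|_{L^{7/2}(\Gamma)}\lesssim1,
\]
uniformly in $z_0$ and $t$.
\end{lem}

\begin{proof}
By \eqref{jac} and the Hausdorff--Young inequality, it suffices to bound $\int|F|^{7/5}|\omega|^{-2/5}d\nu$. The region $|z-z_0|\ge1$ is controlled by \eqref{meas} and the assumptions on $a$. On $|z-z_0|\le1$ we use $|\omega|\ge2|\sin\varphi|$ and integrate first in $s$. This leaves $\int|\varphi-\varphi_0|^{-2/5}|\sin\varphi|^{-2/5}d\varphi\lesssim1$.
\end{proof}

\section{Proof of Lemma \ref{disp}}\label{S3}

\subsection{Study of stationary points}

By \eqref{phase}, $\pd_{\bar z}E=\overline{S'}E$, where
\[
2S'(z)=(t+x)e^z+2n+(t-x)e^{-z}.
\]
One of $|t-x|$, $|t+x|$ is at least $|t|$. In the first case write
\[
2S'=(t-x)e^{-z}(1-c_1e^z)(1-c_2e^z),\qquad c_1,c_2\in\C .
\]
In the second case use the same factorization with $z$, $t-x$ replaced by $-z$, $t+x$. Thus $S'$ has at most two zeros $z_j$ in $\cZ$. Put
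\[
d(z):=\min\big(1,\dist(z,\{z_j\})\big),\qquad \delta(s):=\min\big(1,\dist(s,\{\re z_j\})\big)\le d(z).
\]
Each factor $1-c_je^{\pm z}$ has modulus $\gtrsim d$ and logarithmic derivative $O(1/d)$. Hence
\begin{equation}\label{Sp}
\frac1{|S'|}\lesssim\frac{\rho}{|t|d^2},\qquad \Big|\frac{S''}{S'}\Big|\lesssim\frac1d .
\end{equation}
We also note that $\int d^{-2}d\varphi\lesssim\delta^{-1}$ and $\int d^{-3}d\varphi\lesssim\delta^{-2}$.

\subsection{Proof of the estimate}

Fix a smooth $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\chi(s):=\chi_0(|t|^{1/2}\delta/\rho)$. This function is Lipschitz, has compact support, and satisfies $|\chi'|\lesssim1/\delta$. Set
\[
U:=\frac{\chi aE}{\overline{S'}},\qquad \vartheta:=(1-\chi)aE-E\,\pd_{\bar z}\Big(\frac{\chi a}{\overline{S'}}\Big).
\]
The last derivative includes the jumps of $a$ across $\varphi=0$ and $\varphi=\pi$. Then $aE=\pd_{\bar z}U+\vartheta$.

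On the support of $1-\chi$, either $\rho\ge|t|^{1/2}/2$, or $|s-\re z_j|\le\min(1,2\rho|t|^{-1/2})$ for some $j$. In the second case $\rho$ is comparable to $\cosh\re z_j$. So \eqref{meas} gives
\[
\int(1-\chi)|a|\,d\nu\lesssim\int_{\delta\le2\rho|t|^{-1/2}}\frac{ds}\rho\lesssim|t|^{-1/2}.
\]

Now fix $s$ in the support of $\chi$. By \eqref{meas} and \eqref{symb}, $\int(|a|+|\nabla a|)\,d\varphi\lesssim1$, and the two jumps of $a$ are $O(1)$. By \eqref{Sp}, the contribution of these terms to $U$ and $\vartheta$ at level $s$ is $O(\rho/(|t|\delta^2))$. The two remaining terms obey the same bound:
\[
\int\Big(\frac{|\chi'||a|}{|S'|}+\frac{|a||S''|}{|S'|^2}\Big)d\varphi\lesssim\frac{\rho}{|t|}\int\Big(\frac1{\delta d^2}+\frac1{d^3}\Big)d\varphi\lesssim\frac{\rho}{|t|\delta^2}.
\]
It remains to observe that
\[
\int_{\delta\ge\rho|t|^{-1/2}}\frac{\rho\,ds}{|t|\delta^2}\lesssim|t|^{-1/2}.
\]
Indeed, where $\delta=1$ we have $\rho\le|t|^{1/2}$. Where $\delta=|s-\re z_j|<1$, we replace $\rho$ by $\cosh\re z_j$ and integrate $\delta^{-2}$. \qed

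\section{The direct problem for large data}

Let $(q,p)\in Y$, $b=-(p+q_x)$ and $v=e^r-1$. Then $q\in C_0$ and $b,v\in L^1$. Until Subsection \ref{evol} we take $t=0$ in $S$ and $E$. We write
\[
J(\la)=\la+\la^{-1},\qquad e_\la=e^S=\la^ne^{xJ(\la)/2},
\]
so that $L_0e_\la=0$ and $E=\bar e_\la/e_\la$. For $\psi=e_\la m$, the equation $L_0\psi=V\psi$ becomes
\begin{equation}\label{jost}
P_\la m=V_\la m,\qquad P_\la:=2\pd_x-\la(T-1)-\la^{-1}(T^{-1}-1),\qquad V_\la:=b+\la^{-1}vT^{-1}.
\end{equation}
Given a solution with $m-1\in C_0$, we define
\begin{equation}\label{data}
A(\la):=\int V_\la m,\qquad f(\la):=\int\bar E\,V_\la m,\qquad a:=\frac{\sgn(\im\la)}{4\pi i}\,f .
\end{equation}

\begin{prop}\label{direct}
For every $(q,p)\in Y$ and $\la\in\C^*$, equation \eqref{jost} has exactly one solution with $m-1\in C_0$. The functions $m$ and $f$ are bounded and continuous in $\la$, and $f(\bar\la)=\overline{f(\la)}$. They depend continuously on $(q,p)$, uniformly in $\la$. Moreover,
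\begin{equation}\label{dbar}
\pd_{\bar z}m=aE\,\bar m\ \text{ on }\cZ,\qquad \lim_{s\to+\infty}m=1,\qquad \lim_{s\to-\infty}m=e^{-q}.
\end{equation}
\end{prop}

The proof occupies the next three subsections.

\subsection{The Green function}

Put $\sigma(\alpha):=J(\la e^{i\alpha})-J(\la)$, so that $\re\sigma=2\rho\,(\cos(\alpha+\varphi)-\cos\varphi)$. A Fourier transform in $n$ shows that
\begin{equation}\label{g}
g_\la(n,x):=\frac{\sgn x}{4\pi}\int_{\{\alpha\in\T:\ x\re\sigma(\alpha)<0\}}e^{in\alpha+x\sigma(\alpha)/2}\,d\alpha
\end{equation}
is a fundamental solution of $P_\la$. Taking absolute values,
\begin{equation}\label{gb}
|g_\la(n,x)|\lesssim(1+\rho|x|)^{-1/2}.
\end{equation}
For bounded $x$, formula \eqref{g} shows that $g_\la$ is continuous in $\la$ uniformly in $n$, and that it tends to $0$ as $|n|\to\infty$. Together with \eqref{gb}, this shows that $\la\mapsto g_\la\in L^\infty$ is continuous and that $g_\la*L^1\subset C_0$.

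The symbol of $P_\la$ has at most two zeros in $\T\times\R$, so $P_\la$ has no kernel in $C_0$. Hence, for a constant $c$, the solutions of \eqref{jost} with $m-c\in C_0$ are exactly the bounded solutions of
\[
m=c+K_\la m,\qquad K_\la m:=g_\la*(V_\la m).
\]

The function $G_\la:=e_\la g_\la$ is real, and $G_{\bar\la}=G_\la$. For $\im\la>0$, the substitution $\mu=\la e^{i\alpha}$ gives
\[
G_\la=\frac1{4\pi i}\Big(\mathbf 1_{x>0}\oint_{|\mu|=1}e_\mu\frac{d\mu}\mu-\int_{\bar\la}^{\la}e_\mu\frac{d\mu}\mu\Big),
\]
where the last path crosses the positive axis. Here again $\la$ and $\bar\la$ are decoupled, and
\begin{equation}\label{dG}
\pd_\la G_\la=-\frac{e_\la}{4\pi i\la},\qquad \pd_{\bar\la}G_\la=\frac{\bar e_\la}{4\pi i\bar\la}\qquad(\im\la>0).
\end{equation}

\subsection{A symmetry}

Define $q^\sharp_n=-q_{-n}$ and $p^\sharp_n=p_{-n}$. If $L_0\psi=V\psi$, then $\tilde\psi=e^q\psi$ satisfies
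\[
2\pd_x\tilde\psi_n=e^{r_{n+1}}\tilde\psi_{n+1}+(q_x-p)_n\tilde\psi_n+\tilde\psi_{n-1}.
\]
After the reflection $n\mapsto-n$, this is the equation $L_0\psi=V^\sharp\psi$ of the data $(q^\sharp,p^\sharp)$. Since $q\in C_0$, it follows that $1-K_\la$ is injective on $L^\infty$ if and only if $1-K^\sharp_{1/\la}$ is. When both are invertible,
\begin{equation}\label{sym}
m^\sharp_n(1/\la)=\big(e^qm(\la)\big)_{-n},\qquad A^\sharp(1/\la)=A(\la),\qquad f^\sharp(1/\la)=f(\la).
\end{equation}
For the last two identities, note that $V_\la m=P_\la m$. The function $w=(e^q-1)m$ satisfies $w,w_x\in L^1$, and therefore $\int P_\la w=\int\bar E\,P_\la w=0$. We also have $\int b^\sharp=\int b$.

\subsection{The determinant}

Let $W\in L^1$ satisfy $W\ge|b|+|Tv|$. With respect to the measure $W\,dy$, the operator $K_\la$ has a bounded kernel. So it is Hilbert--Schmidt on $L^2(W\,dy)$ and maps this space into $C_0$. In particular $1-K_\la$ is invertible on $L^2(W\,dy)$ if and only if it is invertible on $L^\infty$.

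We use the following properties of the regularized determinant \cite[Chapter 9]{Si}. The function $\det_2(1-K)$ is continuous in the Hilbert--Schmidt norm, and vanishes exactly when $1-K$ is not invertible. It equals $\exp(-\sum_{j\ge2}\tr K^j/j)$ for $\|K\|_\HS<1$, and is entire along complex lines. Along a $C^1$ family with $1-K$ invertible,
\[
d\log{\det}_2(1-K)=-\tr\big[((1-K)^{-1}-1)\,dK\big].
\]
Define
\[
D(\la):={\det}_2(1-K_\la)\,\exp\Big(\frac{|\im\la|}{2\pi|\la|^2}\int v\Big).
\]
The traces $\tr K_\la^j$ are cyclic integrals in which $g_\la$, $V_\la$ can be replaced by $G_\la$, $V$. Hence $D$ is real, does not depend on $W$, and satisfies $D(\bar\la)=D(\la)$. For real $\la$, the function $g_\la$ is supported in $x\ge0$ or in $x\le0$. All these traces then vanish, and $D=1$.

By \eqref{gb}, $K_\la\to0$ as $\la\to\infty$, both in the Hilbert--Schmidt norm and in the operator norm on $L^\infty$. Let $\Lambda$ be the compact set $\{|\la|\ge1\}\cup\{\infty\}$, and put $K_\infty=0$, $D(\infty)=1$. Then $K_\la$, as an operator on $L^\infty$, and $D$ are jointly continuous on $\Lambda\times Y$. For $D$, we use here that a convergent sequence in $Y$ has a subsequence admitting a common $W$.

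We call $(q,p)$ \emph{regular} if $1-K_\la$ is invertible for all $\la\in\C^*$. Equivalently, $D$ and $D^\sharp$ have no zeros on $\Lambda$. Regular data form an open set.

\begin{proof}[Proof of Proposition \ref{direct}]
\emph{Step 1. Regular data in $C_c^\infty$.} Take $W$ with compact support. Conjugation by $e_\la$ turns $K_\la$ into $G_\la*V$, which is smooth in $\la$ for $\im\la>0$. We have $\psi=e_\la+G_\la*V\psi$, and $\bar\psi$ solves the same equation with $\bar e_\la$ in place of $e_\la$. Also $A=\int e_\la^{-1}V\psi$ and $f=\int\bar e_\la^{-1}V\psi$. Differentiating with \eqref{dG}, we obtain for $\im\la>0$
\begin{equation}\label{dpsi}
\pd_{\bar\la}\psi=\frac{f\,\bar\psi}{4\pi i\bar\la},\qquad \pd_{\bar\la}A=\frac{|f|^2}{4\pi i\bar\la}.
\end{equation}
The sign is reversed for $\im\la<0$. Since $m$ is continuous across the real axis, the equation in \eqref{dbar} holds in the sense of distributions on $\cZ$.

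The operator $\pd_\la G_\la*V$ has rank one, and the derivative formula for $\det_2$ gives
\[
\pd_\la\log{\det}_2(1-K_\la)=\frac1{4\pi i\la}\Big(A-\int b-\frac1\la\int v\Big)\qquad(\im\la>0).
\]
The exponential factor in $D$ cancels the last term. Thus
\begin{equation}\label{dD}
\pd_\la\log D=\frac{\sgn(\im\la)}{4\pi i\la}\Big(A-\int b\Big),\qquad -\Delta\log D=\frac{|f|^2}{4\pi^2|\la|^2}\qquad(\im\la\ne0).
\end{equation}
By \eqref{sym} and \eqref{dD}, the real functions $\log D(\la)$ and $\log D^\sharp(1/\la)$ have the same gradient. Both vanish on $\R\setminus\{0\}$, so
\begin{equation}\label{Dsym}
D(\la)=D^\sharp(1/\la).
\end{equation}
In particular $D\to1$ as $\la\to0$. So $\log D$ is superharmonic in the upper half-plane and tends to $0$ at every boundary point, including $0$ and $\infty$. The minimum principle yields
\begin{equation}\label{D1}
D\ge1,\qquad D^\sharp\ge1 .
\end{equation}

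\emph{Step 2. All data are regular.} Let $(q,p)\in C_c^\infty$. The set of $\varepsilon\in[0,1]$ for which $\varepsilon(q,p)$ is regular is open and contains $0$. It is closed by \eqref{D1}. Hence $(q,p)$ is regular. Since $C_c^\infty$ is dense in $Y$, \eqref{D1} holds on $\Lambda$ for all data in $Y$, and these are regular too.

\emph{Step 3. Conclusion.} The operator $(1-K_\la)^{-1}$ on $L^\infty$ is continuous on $\Lambda\times Y$, and $\Lambda$ is compact. This gives the bounds, the continuity and the limit for $|\la|\ge1$. The case $|\la|\le1$ follows from \eqref{sym}. Uniqueness gives $m(\bar\la)=\overline{m(\la)}$, hence $f(\bar\la)=\overline{f(\la)}$. The equation in \eqref{dbar}, the second equation in \eqref{dD}, and \eqref{Dsym} extend to $Y$ by uniform convergence.
\end{proof}

\subsection{The energy identity}

\begin{prop}\label{energy}
If $(q,p)\in X$, then
\begin{equation}\label{planch}
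H=\frac1{4\pi^2}\int_{\cZ_+}|f|^2\omega\,d\nu .
\end{equation}
Consequently $a\in L^1\cap L^\infty(\nu)$.
\end{prop}

\begin{proof}
We compute in two ways the limit as $R\to\infty$ of
\[
\mathcal I_R:=\frac1R\int_R^{2R}\tau\log D(i\tau)\,d\tau .
\]
For $\la=i\tau$ with $\tau$ large, formula \eqref{g} and Parseval's identity give
\[
|g_\la(n,x)|+\sum_{n'}|g_\la(n',x)|^2\lesssim(1+\tau|x|)^{-1}.
\]
Take $W=|b|+|Tv|\in L^1\cap L^2$, and split $K_\la=K^b+K^v$ according to \eqref{jost}. Clearly $\|K^v\|_\HS\lesssim\tau^{-1}$. Using Young's inequality for $|x-x'|\le1$ and the pointwise bound elsewhere,
\[
\|K^b\|_\HS^2\le\iint W(y)|g_\la(y-y')|^2W(y')\,dy\,dy'\lesssim\frac{\log\tau}\tau .
\]
Therefore
\begin{equation}\label{exp}
\tau\log D(i\tau)=\frac1{2\pi}\int v-\frac\tau{2(2\pi)^2}\int_{\T\times\R}\Pi_\tau|\hat b|^2\,d\theta\,d\xi+o(1),
\end{equation}
where $\Pi_\tau$ is the Fourier transform of the real even function $g_\la(y)g_\la(-y)\in L^2(\Gamma)$.

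Let $0<\theta<\pi$ and $\kappa=\sin(\theta/2)$. For $x>0$, formula \eqref{g} gives
\[
\sum_ne^{-in\theta}g_\la(n,x)g_\la(-n,-x)=-\frac1{8\pi}\int_{-\theta/2}^{\theta/2}e^{-x\kappa J(\tau e^{i\gamma})}\,d\gamma .
\]
Hence
\[
\Pi_\tau(\theta,\xi)=-\frac1{4\pi}\re\int_{-\theta/2}^{\theta/2}\frac{d\gamma}{i\xi+\kappa J(\tau e^{i\gamma})},
\]
and $\tau\Pi_\tau\to-1/(2\pi)$ pointwise.

We claim that $R^{-1}\int_R^{2R}\tau|\Pi_\tau|\,d\tau\lesssim1$ uniformly in $(\theta,\xi)$. For $\theta\le\pi/2$, the real part of the denominator is $\gtrsim\theta\tau$, which suffices. For $\theta\ge\pi/2$, take $J(\tau e^{i\gamma})$ as a new variable. Its Jacobian with respect to $\tau\,d\tau\,d\gamma$ is comparable to $1$, and a Cauchy kernel has integral $O(R)$ over a disc of radius $3R$. This proves the claim. Dominated convergence in \eqref{exp} now gives
\begin{equation}\label{lim1}
\mathcal I_R\longrightarrow\frac1{2\pi}\int\Big(\frac{b^2}2+v\Big).
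\end{equation}

On the other hand, $\log D$ is bounded and superharmonic in the upper half-plane, with zero boundary values. By the Riesz decomposition and \eqref{dD}, it is the Green potential
\[
\log D(i\tau)=\frac1{8\pi^3}\int_{\cZ_+}\log\Big|\frac{i\tau-\bar\la}{i\tau-\la}\Big|\,|f(\la)|^2\,d\nu .
\]
The kernel multiplied by $\tau$ is positive and tends to $2\im\la$. It is at most $8\im\la$ if $|i\tau-\la|\ge\tau/2$. Otherwise $\im\la$ is comparable to $\tau$, and the product is $\lesssim\tau\log(4\tau/|\tau-\im\la|)$. So its average over $[R,2R]$ is $\lesssim\im\la$. Fatou's lemma and \eqref{lim1} show that $\int_{\cZ_+}|f|^2\im\la\,d\nu<\infty$. Dominated convergence then gives
\[
\int\Big(\frac{(p+q_x)^2}2+v\Big)=\frac1{2\pi^2}\int_{\cZ_+}|f|^2e^s\sin\varphi\,d\nu .
\]
By \eqref{sym}, the same holds with $p-q_x$ and $e^{-s}$. Averaging the two identities and using $\int r=0$, we obtain \eqref{planch}.

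Finally, \eqref{meas} shows that $\{|\omega|\le1\}$ has finite measure and that $|\omega|^{-1}$ is integrable on its complement. Since $f$ is bounded, \eqref{planch} and the Cauchy--Schwarz inequality give $f\in L^1(\nu)$.
\end{proof}

\subsection{Regularity of the scattering data}

\begin{prop}\label{reg}
Under the first assumption of Theorem \ref{T2}, $a$ satisfies the hypotheses of Lemma \ref{disp}.
\end{prop}

\begin{proof}
By symmetry we may take $|\la|\ge1$ and $\im\la>0$. We may also take data in $C_c^\infty$. Indeed, the constants below depend only on the weighted norms in Theorem \ref{T2} and on $\sup_\Lambda\|(1-K_\la)^{-1}\|$, and these stay bounded along an approximating sequence.

Let $\ell:=\pd_\la\log e_\la=n/\la+x(1-\la^{-2})/2$, and let $m_1$ solve $m_1=\ell+K_\la m_1$. By \eqref{dG} and \eqref{dpsi},
\[
\pd_\la f=\int\bar E\,V_\la m_1-\frac{Af}{4\pi i\la},\qquad \pd_{\bar\la}f=-\int\bar E\,\bar\ell\,V_\la m+\frac{\bar Af}{4\pi i\bar\la}.
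\]
Suppose that $w$ is bounded and $w=K_\la w+g_\la*F$ with $F\in C_c^\infty$. Then $w$ is smooth in $x$, by the differential equation, and
\[
w_x=K_\la w_x+g_\la*\big(F_x+(\pd_xV_\la)w\big).
\]
Differentiating once more, we get $\sum_{j\le2}\|\pd_x^jw\|_\infty\lesssim\sum_{j\le2}\|\pd_x^jF\|_1$. Apply this to $w=m-1$, $F=V_\la1$, and to $w=m_1-\ell$, $F=V_\la\ell$. We find that $V_\la m$, $\bar\ell V_\la m$ and $V_\la m_1$ are bounded in $L^1$, together with two $x$-derivatives. Two integrations by parts give
\[
|f|+|\pd_\la f|+|\pd_{\bar\la}f|\lesssim(1+|\xi|)^{-2}.
\]
This implies \eqref{symb}, because $\pd_z=\la\pd_\la$ and $|\omega|\le|\xi|+2$.
\end{proof}

\subsection{Time evolution}\label{evol}

We now restore $t$ in $S$, so that $e_\la=e^S$ and $E$ depend on time.

\begin{prop}\label{time}
Let $q$ solve \eqref{toda} with data in $X$, and let $m(t)$ be associated with $(q(t),q_t(t))$. Then $\int\bar E\,V_\la m$ does not depend on $t$. Hence \eqref{dbar} holds at every time, with $E$ given by \eqref{phase} and with the function $a$ of the initial data.
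\end{prop}

\begin{proof}
By continuity it suffices to consider data in $C_c^\infty$. Then $b$, $v$ and all their derivatives are continuous in $t$ with values in $L^1$. So $m-1$ is $C^1$ in $t$ with values in $C_0$, and $m$ is smooth in $x$ with bounded derivatives. Let $\psi=e_\la m$ and
\[
w:=e_\la^{-1}(M_0-V')\psi=2m_t-\la(T-1)m+\la^{-1}(T^{-1}-1)m-bm+\la^{-1}vT^{-1}m .
\]
This function belongs to $C_0$, and it solves \eqref{jost} by \eqref{lax}. Hence $w=0$, that is, $M_0\psi=V'\psi$. It follows that $M_0V\psi=M_0L_0\psi=L_0V'\psi$. The transposes of $L_0$ and $M_0$ annihilate $\bar e_\la^{-1}$, so
\[
2\frac d{dt}\int\bar e_\la^{-1}V\psi=\int\bar e_\la^{-1}M_0V\psi=\int\bar e_\la^{-1}L_0V'\psi=0 .\qedhere
\]
\end{proof}

\section{Nonlinear estimates}

Fix a solution with data in $X$, and let $a\in L^1\cap L^\infty(\nu)$ be given by its initial data. Define
\begin{equation}\label{u}
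u:=\frac1\pi\int_\cZ aE\,d\nu=\im\frac1{(2\pi)^2}\int_{\cZ_+}\frac f\omega\,e^{-i(n\theta+x\xi+t\omega)}\,d\theta\,d\xi .
\end{equation}
This is a bounded real solution of \eqref{lin}. Write the last expression as $\im Z$. Then $Z_t=-i\Omega Z$, with $\Omega$ acting as a Fourier multiplier. Plancherel's theorem, \eqref{jac} and \eqref{planch} give
\begin{equation}\label{HH}
H_0[u]=\frac12\|\Omega Z\|_2^2=\frac1{4\pi^2}\int_{\cZ_+}|f|^2\omega\,d\nu=H[q].
\end{equation}

Bounded holomorphic functions on $\cZ$ are constant. So \eqref{dbar} yields, for each $(t,y)$,
\begin{equation}\label{inteq}
m=1+\cC(aE\bar m),\qquad e^{-q}=1-\frac1\pi\int aE\,\bar m\,d\nu .
\end{equation}
The next lemma is a form of the similarity principle. It replaces a smallness condition on $a$.

\begin{lem}\label{vekua}
If $F\in L^1\cap L^\infty(\nu)$, $w$ is bounded and $w=\cC(aE\bar w+F)$, then $|w|\le C\,|k|*|F|$. The constant depends only on $\|a\|_1+\|a\|_\infty$.
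\end{lem}

\begin{proof}
Let $\beta=\cC(aE\bar w/w)$, where the quotient is $0$ at the zeros of $w$. By \eqref{kb}, $\|\beta\|_\infty\lesssim\|a\|_1+\|a\|_\infty$. Both $w$ and $\beta$ belong to $W^{1,4}_{\rm loc}$, and $\pd_{\bar z}(e^{-\beta}w)=e^{-\beta}F$. Thus $e^{-\beta}w-\cC(e^{-\beta}F)$ is bounded and holomorphic. It tends to $0$ as $s\to+\infty$, so it vanishes.
\end{proof}

Let $h=\cC(aE)$. By \eqref{inteq}, Lemma \ref{vekua} applies to $w=m-1-h$ with $F=aE\bar h$. We obtain the following bounds, the second by letting $s\to-\infty$ in the first:
\begin{equation}\label{main}
|m-1-h|\lesssim|k|*(|a||h|),\qquad |e^{-q}-1+u|\lesssim\int|a||h|\,d\nu .
\end{equation}
In particular
\begin{equation}\label{sup}
\|e^{-q(t)}-1\|_\infty\lesssim\mathcal M(t).
\end{equation}
By Corollary \ref{corM}, $\|q(t)\|_\infty\to0$. Since $q$ is continuous in time with values in $L^\infty$, it is bounded on $\R\times\Gamma$.

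\medskip

Let $\mathcal T$ be the space of real linear waves $\eta=\int a_1E\,d\nu$ with $a_1\in C_c^\infty(\cZ_+\cup\cZ_-)$. It is invariant under $\pd_t$. Each $\eta(t)$ is a Schwartz function, with Fourier transform $\sum_\pm c_\pm(\zeta)e^{\pm it\Omega(\zeta)}$, where $c_\pm$ are smooth and compactly supported in $\{\theta\ne0\}$. The norm $\|\eta(t)\|_2$ is bounded, and $\|\eta(t)\|_\infty\to0$ by Corollary \ref{corM}. Hence $\|\eta(t)\|_{7/3}\to0$.

\begin{prop}\label{weak}
For every $\eta\in\mathcal T$, $\int(q-u)(t)\,\eta(t)\to0$ as $|t|\to\infty$.
\end{prop}

\begin{proof}
Insert the first equation of \eqref{inteq} into the second and use Fubini's theorem. With
\[
h^*(z'):=\frac1\pi\int\overline{k(z-z')}\,a(z)E(z)\,d\nu(z),
\]
we find $e^{-q}-1=-u-\int\bar a\bar E\,m\,h^*\,d\nu$. Therefore $q-u=B+\mathcal R$, where
\[
B:=\int\bar a\bar E\,h^*\,d\nu,\qquad \mathcal R:=\int\bar a\bar E\,(m-1)h^*\,d\nu+(e^{-q}-1+q).
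\]

By Lemma \ref{HY}, the functions $u$, $h(z)$ and $h^*(z)$ are bounded in $L^{7/2}(\Gamma)$, uniformly in $z$ and $t$. By \eqref{main}, \eqref{kb} and Minkowski's inequality, so are $m(z)-1$ and $e^{-q}-1$. Since $q$ is bounded, $|e^{-q}-1+q|\lesssim|e^{-q}-1|^2$. H\"older's inequality gives $\sup_t\|\mathcal R(t)\|_{7/4}<\infty$. Hence $|\int\mathcal R\eta|\lesssim\|\eta(t)\|_{7/3}\to0$.

For the quadratic term we have
\[
\int B\eta=\frac1\pi\sum_\pm\iint a(z)\,\overline{a(z')k(z-z')}\,c_\pm(\zeta-\zeta')\,e^{-it\Phi_\pm}\,d\nu(z)\,d\nu(z'),
\]
where $\Phi_\pm=\omega(z)-\omega(z')\mp\Omega(\zeta-\zeta')$. The amplitude is integrable by \eqref{kb}. On each product of two strips, use $(\zeta,\zeta')$ as coordinates. There
\[
\pd_\xi\pd_{\xi'}\Phi_\pm=\pm(\pd_\xi^2\Omega)(\zeta-\zeta')\ne0\qquad\text{for }\theta\neq\theta'.
\]
So $\nabla\Phi_\pm\ne0$ almost everywhere, and $\Phi_\pm$ pushes the amplitude forward to an absolutely continuous measure on $\R$. The Riemann--Lebesgue lemma gives $\int B\eta\to0$.
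\end{proof}

\section{Decay and scattering}

\begin{proof}[Proof of Theorem \ref{T1}]
Uniform decay was shown after \eqref{sup}. Let $w=q-u$, and let $\langle\cdot,\cdot\rangle$ be the bilinear form with $\langle w,w\rangle=2H_0[w]$. Since $r$ is bounded, $\|r(t)\|_2^2\lesssim H$. So $H_0[w](t)$ is bounded.

Fix $\eta\in\mathcal T$ and put $I(t)=\langle w,\eta\rangle$. Integrating by parts,
\[
I=\int(w_t\eta_t-w\eta_{tt})=\frac d{dt}\int w\eta_t-2\int w\eta_{tt}.
\]
By Proposition \ref{weak}, $\int_t^{t+1}I\to0$ as $|t|\to\infty$. On the other hand, \eqref{toda} and \eqref{lin} give
\[
|I'(t)|=\Big|\int\eta_t\,(1-T)(v-r)\Big|\lesssim\|r\|_2^2\,\|\eta_t\|_\infty\longrightarrow0 .
\]
Hence $I(t)\to0$. By \eqref{u} and \eqref{HH}, $u$ is a limit of elements of $\mathcal T$ in the conserved norm $H_0^{1/2}$. It follows that $\langle w,u\rangle\to0$.

Next,
\[
|H_0[q](t)-H[q]|\lesssim\|r(t)\|_\infty\|r(t)\|_2^2\longrightarrow0 .
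\]
Using \eqref{HH}, we conclude that
\[
H_0[w]=H_0[q]-H_0[u]-\langle w,u\rangle\longrightarrow0\qquad\text{as }|t|\to\infty .
\]

Finally, suppose two solutions have the same $u$, even up to a constant. By \eqref{u} they have the same $f$. Lemma \ref{vekua} with $F=0$ shows that they have the same $m$, and \eqref{inteq} shows that they coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The data belong to $X$. By Proposition \ref{reg} and Corollary \ref{corM}, $\mathcal M(t)\lesssim|t|^{-1/2}$ for $|t|\geq1$. As $q$ is bounded, the upper bound follows from \eqref{sup}. The lower bound is proved in Appendix \ref{B}.
\end{proof}

\appendix

\section{The Lax identity and global existence}\label{A}

Let $\pd_\pm=\pd_t\pm\pd_x$, $L_+=\pd_+-T-b$ and $L_-=\pd_-+e^rT^{-1}$. Then $L_0-V=L_+-L_-$ and $M_0-V'=L_++L_-$. We compute
\[
[L_+,L_-]=\big(\pd_-b_n+e^{r_n}-e^{r_{n+1}}\big)+e^{r_n}\big(\pd_+r_n-b_n+b_{n-1}\big)T^{-1}.
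\]
The first bracket vanishes by \eqref{toda}, and the second by the definition of $b$. This proves \eqref{lax}.

The group of $\pd_t^2-\pd_x^2$ is strongly continuous on $X$, and $\|q\|_\infty\le\|q_x\|_1$. So the right-hand side of \eqref{toda} is locally Lipschitz from $X$ to $L^1\cap L^2$. The contraction principle gives local solutions, continuous dependence, finite speed in $x$, and persistence of $x$-derivatives in $L^1\cap L^2$. Conservation of $H$ follows by approximation.

Suppose $|r_n(t,x_0)|=N\ge1$. Then $|r_n|\ge N/2$ on an interval of length $\gtrsim N^2/H$, on which $e^{r_n}-1-r_n\gtrsim N$. Hence $N^3\lesssim H^2$, and $r$ is bounded in terms of $H$. It follows that
\begin{equation}\label{linear}
|e^{r_n}-e^{r_{n+1}}|\le C(H)\big(|q_{n-1}|+|q_n|+|q_{n+1}|\big).
\end{equation}
Gronwall's inequality now gives global existence in $X$.

\section{Optimality of the decay rate}\label{B}

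Let the data be supported in $|n|,|x|\le L$. By time reversal we may assume $t>0$. The sum $Q=\sum_nq_n$ solves $Q_{tt}=Q_{xx}$, because the right-hand side of \eqref{toda} telescopes. By assumption $Q\not\equiv0$. From d'Alembert's formula there are a sign, a number $|x_0|\le L$ and $c_0>0$ such that
\begin{equation}\label{Q}
|Q(t,\pm t+x_0)|=c_0\qquad\text{for all }t>L .
\end{equation}

Put $\alpha=t-x+L$ and $\beta=t+x+L$. The solution is supported in $\alpha,\beta\ge0$. For $N\ge1$ let $\mathcal Q=\sup_n\min(e^{|n|},N)|q_n|$, extended by $0$ to $t<0$. D'Alembert's formula and \eqref{linear} give
\[
\mathcal Q(\alpha,\beta)\le C+C\int_0^\alpha\!\!\int_0^\beta\mathcal Q,
\]
with $C$ independent of $N$. By iteration,
\[
\mathcal Q\le C\sum_{j\geq0}\frac{(C\alpha\beta)^j}{(j!)^2}\le Ce^{2\sqrt{C\alpha\beta}}.
\]
On the line in \eqref{Q} we have $\alpha\beta\lesssim t$ for large $t$. Letting $N\to\infty$, we get $|q_n|\le Ce^{C_1\sqrt t-|n|}$ there. So the terms with $|n|>2C_1\sqrt t$ contribute $o(1)$ to $Q$, and
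\[
c_0\le(4C_1\sqrt t+1)\,\|q(t)\|_\infty+o(1).
\]
This is the lower bound in Theorem \ref{T2}. \qed

\end{document}
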